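# The Sobolev transition threshold of two-dimensional Couette flow is exactly 1/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** Couette flow on $\mathbb T\times\mathbb R$ with viscosity $\nu$ is known to be stable under Sobolev perturbations of size $c\nu^{1/3}$. We prove that this is sharp up to a power of $|\log\nu|$. In every Sobolev space we construct perturbations of size $\nu^{1/3}|\log\nu|^{C}$ for which exponential enhanced dissipation, inviscid damping and boundedness of the vorticity profile all fail. For every $\beta<1/3$, there are perturbations of size $\nu^\beta$ whose non-shear part stays above $\nu^{1/3}$ in $L^2$ until time $\nu^{-1/3-\tau}$, with $\tau>0$.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. A perturbation $u=(u^1,u^2)$ of the Couette flow $(y,0)$ on $\mathbb T\times\mathbb R$ has vorticity satisfying
$$\partial_t\omega+y\partial_x\omega+u\cdot\nabla\omega=\nu\Delta\omega,\qquad u=(-\partial_y,\partial_x)\Delta^{-1}\omega. \tag{1.1}$$
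Write $\bar\omega$ for the average in $x$, and $\omega_{\ne}=\omega-\bar\omega$.

The transition threshold problem [BGM, MZ] asks how large a perturbation can be and still decay like a solution of the linearized equation. The central estimate is enhanced dissipation:
$$\|\omega_{\ne}(t)\|_{L^2}\le Ce^{-c\nu^{1/3}t}\|u_{\rm in}\|_{H^{\sigma+1}}. \tag{1.2}$$
Let $\beta(\sigma)$ be the infimum of those $\beta$ for which (1.2) holds, with $C,c>0$ independent of small $\nu$, whenever $\|u_{\rm in}\|_{H^{\sigma+1}}\le\nu^\beta$.

### Previous results

Bedrossian, Vicol and Wang [BVW] proved Sobolev stability at size $\nu^{1/2}$. Masmoudi and Zhao [MZ] reached $c\nu^{1/3}$ for $\sigma\ge40$. They obtained inviscid damping, a polynomial form of enhanced dissipation, and a uniform $H^\sigma$ bound on the profile. Wei and Zhang [WZ] lowered the regularity and obtained the exponential rate. In particular, $\beta(\sigma)\le1/3$ for $\sigma\ge3$. Larger perturbations are stable in Gevrey classes [BMV, LMZ2].

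The known instability results concern other settings.

- Li, Masmoudi and Zhao [LMZ1] showed that the exponent $1/2$ is sharp for vorticity that is only $L^2$ in $y$.
- Deng and Masmoudi [DM] proved long-time instability for the Euler equations in low Gevrey classes.
- Zhao and Zi [ZZ], following Bedrossian's collisionless construction [B], recently proved that $1/3$ is sharp for the Vlasov–Poisson–Landau equation. Their instability is inflation of high Sobolev norms before the time $\nu^{-1/3}$.

For (1.1) with smooth data, the exponent $1/3$ is often called optimal on the basis of echo heuristics. To our knowledge, no matching lower bound has been proved.

### New results

**Theorem 1.** There is $\nu_0>0$ with the following property. Let $0<\nu<\nu_0$ and $\sigma\ge0$, and let $N$ be an integer with
$$(\sigma+1)\log(1/\nu)\le N\le\nu^{-1/4000}.$$
Then there is a real, divergence-free Schwartz field $u_{\rm in}$, with zero average in $x$ and
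$$\|u_{\rm in}\|_{H^{\sigma+1}}\le N^{800(\sigma+1)}\nu^{1/3},$$
for which the solution of (1.1) satisfies:

1. $\|\omega_{\ne}(t)\|_{L^2}\ge\nu^{1/3}$ for all $0\le t\le N\nu^{-1/3}$.
2. Every subinterval of $[0,N\nu^{-1/3}]$ of length $\nu^{-1/3}$ contains a time at which $\|u^2(t)\|_{L^2}\ge\nu^{1/3}$.
3. $\|\bar\omega(t)\|_{H^\sigma}\ge\nu^{1/3}(N^{-4}\nu^{-1/3})^{\sigma}$ for $\nu^{-1/3}\le t\le N\nu^{-1/3}$.

**Corollary 2.** Fix $\sigma\ge0$.

(a) On the ball $\|u_{\rm in}\|_{H^{\sigma+1}}\le\nu^{1/3}|\log\nu|^{801(\sigma+1)}$, none of the following holds with $C,c>0$ independent of $\nu$:

- the enhanced dissipation estimate (1.2);
- the inviscid damping estimate $\|u^2(t)\|_{L^2}\le C(1+t)^{-c}\|u_{\rm in}\|_{H^{\sigma+1}}$;
- if $\sigma>0$, the profile bound $\|\omega(t,x+\Psi(t,y),y)\|_{H^\sigma}\le C\|u_{\rm in}\|_{H^{\sigma+1}}$, however $\Psi$ is chosen.

(b) Let $0\le\beta<1/3$ and $\tau=\frac{1/3-\beta}{2000(\sigma+1)}$. For all small $\nu$ there are data with $\|u_{\rm in}\|_{H^{\sigma+1}}\le\nu^\beta$ and $\|\omega_{\ne}(t)\|_{L^2}\ge\nu^{1/3}$ for all $t\le\nu^{-1/3-\tau}$.

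Hence $\beta(\sigma)\ge1/3$ for every $\sigma$, and **$\beta(\sigma)=1/3$ for every $\sigma\ge3$.**

*Proof.* For (a), take $N=\lceil(\sigma+1)\log(1/\nu)\rceil$. Estimate (1.2) at $t=N\nu^{-1/3}$ would give $1\le Ce^{-cN}N^{800(\sigma+1)}$, which is false for small $\nu$. The other two estimates contradict parts 2 and 3 of the theorem, since a shift in $x$ does not change $\bar\omega$. For (b), take $N=\lceil\nu^{-\tau}\rceil$. ∎

The numerical exponents are not optimized. We make no claim about the time-integrated or polynomial variants of (1.2) considered in [MZ], or about time-integrated damping of the velocity.

### Method

Liu, Zhang and Zhao [LZZ] show on $\mathbb R^2$ that, in variables adapted to the linear propagator, even a large perturbation of Couette flow relaxes to a linear diffusive profile. The cost is only polynomial in its relative Reynolds number. On the plane, the profile is determined by the total vorticity.

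On the cylinder the diffusive profiles are shear flows, and no conservation law selects one. We prove a relaxation result with polynomial losses for a family of large data, and use this freedom to *prescribe* the profile. The profile we choose is a small perturbation for horizontal period $2\pi/K$, with $K$ large, so it can be reached under control. For period $2\pi$ it is neutrally stable, and it sustains a long train of echoes.

The first stage is an echo chain descending in horizontal frequency, as in [BM, DM, DZ1]. As in [ZZ], its background wave is already mixed at the initial time. The second stage is a chain ascending in vertical frequency, which Deng and Zillinger [DZ2] found in a linear inviscid model. The error estimate combines a Volterra argument, as in Landau damping [MV], with Chemin's solution-dependent radius of analyticity [Ch]. The main technical point is the weight (4.5). It matches the amplification of every echo in the first chain up to a factor $1+O(1/N)$.

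## 2. Notation

All implicit constants are absolute. We take $\nu_0$ small, so that $N$ is large. Set
$$K=N^{120},\qquad \eta=N^{-3}\nu^{-1/3},\qquad H=\eta/K,\qquad D=K^5,\qquad a=K^3,$$
$$\gamma=K^{-2},\qquad n=N^4,\qquad T_1=N^{-75}\eta=N^{45}H,\qquad T_2=(n+\tfrac12)\eta .$$
These definitions and the hypothesis on $N$ give
$$\eta\ge K^{11},\qquad \nu\eta^3=N^{-9},\qquad \nu K^2T_1^3=N^6,\qquad \log T_2\le N. \tag{2.1}$$

Frequencies are $p=(k,\xi)$ and $q=(l,\zeta)$ in $\mathbb Z\times\mathbb R$. The measure $dp$ is counting measure times Lebesgue measure. Put
$$\xi_t=\xi-kt,\qquad d_t(p)=k^2+\xi_t^2 .$$
We shift time by $D$ and write
$$\omega(t-D,x,y)=\int f(t,p)\,e^{i(kx+\xi_ty)}\,dp,\qquad t\ge D.$$
Then (1.1) becomes $Lf=Q(f,f)$, where
$$L=\partial_t+\nu d_t,\qquad Q(g_1,g_2)(t,p')=\int_{p+q=p'}\frac{\xi l-k\zeta}{d_t(p)}\,g_1(t,p)\,g_2(t,q)\,dp .$$
The propagator of $L$ satisfies
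$$E(t,s,p):=\exp\Big(-\nu\int_s^td_{t'}(p)\,dt'\Big)\le e^{-\nu k^2(t-s)^3/12}. \tag{2.2}$$

The *reflection* of $g$ is $g(t,-p)$. Both $L$ and $Q$ commute with reflection. Our $f$ is real and even in $p$, so $\omega$ is real. The *mass* of $g$ is $|g|_1=\int|g|\,dp$. A pair $(t,p)$ is *resonant* if $|\xi_t|<a$.

## 3. A stability estimate

Fix $I=[t_0,T]\subset[D,T_2]$ and $h\in[0,T]$. Define
$$v_t(p)=\frac{|k|+|\xi_t|/(h+t)}{d_t(p)},\qquad \theta_t=\frac{h+T}{h+t}\ge1,\qquad V_s(p)=\int_s^T\theta_tv_t(p)\,dt,$$
$$c_t(p,q)=\frac{|\xi l-k\zeta|}{d_t(p)},\qquad [p]=|\xi|+2T|k|,\qquad M=N^2KT,\qquad \mu=\frac{2N}{a}.$$

**Lemma 3.** For $s\in I$:

(a) $c_s(p,q)\le v_s(p)\big(|\zeta|+(h+s)|l|\big)\le v_s(p)[q]$.

(b) $c_s(p,q)V_s(p+q)\le20\,T\,v_s(p)$.

(c) $\int_Iv_t(p)\,dt\le\frac{\pi}{|k|}(1+D^{-1/2})$ if $k\ne0$.

(d) $\int_Iv_t(p)\mathbf 1_{|\xi_t|\ge a}\,dt\le\mu$.

*Proof.* Since $\xi l-k\zeta=\xi_sl-k(\zeta-ls)$, we have
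$$c_s(p,q)\le v_s(p)\max\big(|\zeta-ls|,(h+s)|l|\big). \tag{3.1}$$
This gives (a).

For (b), put $p'=p+q=(k',\xi')$, so that $c_s(p,q)=c_s(p,p')$. Apply (3.1) with $p'$ in place of $q$. For $t\ge s$, the maximum is at most $|\xi'_t|+(h+t)|k'|$. Therefore
$$\frac{c_s(p,q)V_s(p')}{v_s(p)}\le 2T\int_s^T\frac{\big(|k'|+|\xi'_t|/(h+t)\big)^2}{d_t(p')}dt\le4T\int_s^T\Big(\frac{k'^2}{d_t(p')}+\frac1{t^2}\Big)dt\le20T.$$
Here we used $\int_{\mathbb R}dt/d_t(p)=\pi/k^2$ for $k\neq0$. The same identity and Cauchy–Schwarz, applied to $\int t^{-1}d_t^{-1/2}dt$, give (c). In (d), the two terms of $v_t$ contribute at most $2/a$ and $(\log T)/a$. ∎

Call a continuous weight $w_t(p)\ge1$ *admissible* if
$$w_t(p+q)\le w_t(p)w_t(q),\qquad w_t(p)E(t,s,p)\le2w_s(p)\quad(s\le t).$$
Define
$$X(g)=\int\sup_{t\in I}w_t|g|\,dp,\qquad Y(g)=\int_I\!\int w_tv_t|g|\,dp\,dt .$$
Let $X^+,Y^+$ be the same norms with $w^+=we^{[p]/M}$ in place of $w$. Let $Z^+(g)=\sup_t\int[p]w_t^+|g|\,dp$. Parts (a) and (b) of Lemma 3 give
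$$\iint w^+|Q(g_1,g_2)|\le Y^+(g_1)Z^+(g_2),\qquad \iint w^+V|Q(g_1,g_2)|\le20T\,Y^+(g_1)X^+(g_2). \tag{3.2}$$
Finally, set
$$U_s(p)=\int_s^T\mathbf 1_{|\xi_t|<a}\,\theta_tv_t(p)w_t(p)E(t,s,p)\,dt\le2w_s(p)V_s(p).$$

In the next statement, $f$ solves $Lf=Q(f,f)$ on $I$ and $F$ is an approximate solution. Both are real and even in $p$, and their velocities are Lipschitz in time with values in every Sobolev space. The function $P$ is the large part of $F$. Put $r=f-F$, $\mathcal E=Q(F,F)-LF$, and
$$e_X=\int w^+_{t_0}|r(t_0)|+\iint w^+|\mathcal E|,\qquad e_Y=\int w^+_{t_0}V_{t_0}|r(t_0)|+\iint w^+V|\mathcal E| .$$

**Proposition 4.** Let $w$ be admissible. Let $0<\kappa<1$, $\Gamma\ge Z^+(F)$ and $\delta\ge e_X+\Gamma e_Y/\kappa$, with $\Gamma,\delta>0$. Assume that, for every resonant $(s,p)$,
$$\int c_s(p,q)\,|P(s,q)|\,e^{[q]/M}\,U_s(p+q)\,dq\le(1-\kappa)\,\theta_sv_s(p)w_s(p). \tag{P}$$
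Assume also that, with $c_0=10^{-4}$,
$$\Gamma\big(\mu+\mu TX^+(P)+TY^+(F)\big)+T\big(X^+(F-P)+\delta\big)\le c_0\kappa, \tag{S1}$$
$$M\big(Y^+(F)+\delta/\Gamma\big)\le c_0. \tag{S2}$$
Then $X(r)\le32\delta$ and $Y(r)\le5\delta/\Gamma$.

*Proof.* The error satisfies
$$Lr=Q(F+r,r)+Q(r,F)+\mathcal E. \tag{3.3}$$
To justify the computations, first multiply the right side and the initial value by the indicator of $\{R^{-1}\le|p|\le R\}$. The result is an ODE. All quantities below are then finite and continuous in the final time, and our bounds do not depend on $R$. As $R\to\infty$, the truncated velocity converges to that of $r$ in $C(I;L^2)$, by the usual energy estimate for Galerkin approximations of a smooth solution. Fatou's lemma transfers the bounds to $r$.

Let $\tilde w_t=w_te^{\lambda(t)[p]/M}$, where
$$\lambda(t_0)=1,\qquad \dot\lambda=-4M\int\tilde w_tv_t|F+r|\,dp .$$
Write $\tilde X,\tilde Y$ for the norms of $r$ with weight $\tilde w$ on $[t_0,t_1]$. Assume, as a bootstrap hypothesis, that $\lambda\ge0$ and $\tilde X\le100\delta$ on this interval. Then $\tilde w$ is submultiplicative and $w\le\tilde w\le w^+$.

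*Amplitude.* Duhamel's formula gives
$$\tilde w_t|r(t)|\le2e^{-(1-\lambda(t))[p]/M}w^+_{t_0}|r(t_0)|+2\int_{t_0}^te^{-(\lambda(s)-\lambda(t))[p]/M}\tilde w_s|Lr(s)|\,ds .$$
Hence both $\tilde X$ and $\mathcal Z:=\iint|\dot\lambda|M^{-1}[p]\tilde w|r|$ are at most $2\int w_{t_0}^+|r(t_0)|+2\iint\tilde w|Lr|$. By Lemma 3(a), the first two terms of (3.3) contribute at most $\mathcal Z/4$ and $\Gamma\tilde Y$ to $\iint\tilde w|Lr|$. It follows that
$$\tilde X\le4(e_X+\Gamma\tilde Y). \tag{3.4}$$

*Velocity.* Let $Y_{\rm res}=\iint\mathbf 1_{|\xi_t|<a}\theta\tilde wv|r|$. By Lemma 3(d), $\tilde Y\le Y_{\rm res}+\mu\tilde X$. Duhamel's formula and Fubini's theorem give
$$Y_{\rm res}\le\int U_{t_0}e^{[p]/M}|r(t_0)|+\iint U_se^{\lambda(s)[p]/M}|Lr(s)| .$$
Write $Lr=\mathcal E+Q(F,r)+Q(r,F-P+r)+Q(r,P)$. In the last term, split $r$ into its resonant and nonresonant parts. By (P), the resonant part contributes at most $(1-\kappa)Y_{\rm res}$. For the other bilinear terms, use $U\le2wV$ and parts (b) and (d) of Lemma 3. We obtain
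$$\kappa\tilde Y\le2e_Y+40\big(\mu+\mu TX^+(P)+TY^+(F)\big)\tilde X+40T\big(X^+(F-P)+\tilde X\big)\tilde Y .$$
By (S1) and the bootstrap hypothesis, $\Gamma\tilde Y\le4\Gamma e_Y/\kappa+80c_0\tilde X$. Together with (3.4), this gives $\tilde X\le32\delta$ and $\Gamma\tilde Y\le5\delta$.

Finally, (S2) gives $1-\lambda\le4M(Y^+(F)+\tilde Y)\le20c_0$. Both bootstrap hypotheses have been improved, so they hold on all of $I$. ∎

## 4. First stage: relaxation to a prescribed profile

In this section $I=[D,T_1]$ and $h=0$.

### 4.1. The approximate solution

Fix an even $\chi_0\ge0$ in $C_c^\infty(-1,1)$ with integral $1$, and let $\chi(\xi)=D\chi_0(D\xi)$. Put $\varepsilon=N^2/(\pi H)$. For $\alpha\in\{0,1\}$, let $P^\pm$ and $G_N^\alpha$ solve $Lg=0$ with
$$P^\pm(D)=\varepsilon\,\mathbf 1_{k=\pm K}\,\chi(\xi),\qquad G_N^\alpha(D)=b\gamma^\alpha\,\mathbf 1_{k=NK+\alpha}\,\chi(\xi-\eta).$$
The number $b>0$ is chosen below.

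The intervals
$$J_j=\Big[\frac H{j+1/4},\frac H{j-1/4}\Big],\qquad 1\le j\le N,$$
are disjoint and lie in $[D,2H]$. For $j=N,\dots,1$, define
$$LG^\alpha_{j-1}=\mathbf 1_{J_j}Q(G_j^\alpha,P^-),\qquad LB^\alpha_j=\mathbf 1_{J_j}Q(G_j^\alpha,P^+),$$
with zero data at $t=D$. We call these functions *waves*. The wave $G_j^\alpha$ lives on $k=jK+\alpha$, and $B_j^\alpha$ lives on $k=(j+1)K+\alpha$. Both are supported in $|\xi-\eta|\le(N+1)/D$.

Let $P=P^++P^-$. Let $G$ be the sum of all the $G_j^\alpha$, all the $B_j^\alpha$, and their reflections. Let $A$, the active part, be the sum of the $\mathbf 1_{J_j}G_j^\alpha$ with $j\ge1$ and their reflections. Set $F=P+G$.

**The initial datum of Theorem 1 is $f(D)=F(D)$.** Since $LF=Q(A,P)$, the residual is
$$\mathcal E=Q(F-A,F)+Q(A,G). \tag{4.1}$$

Suppose $j\ge1$ and $t\in I\setminus J_j$. On the support of $G_j^\alpha$,
$$|\xi_t|\ge\frac{\eta}{4j+1}-1-T_1\ge\frac\eta{6N},$$
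and $\xi_t$ changes sign across $J_j$. The bound $|\xi_t|\ge\eta/(6N)$ also holds wherever $G_0^\alpha$ or $B_j^\alpha$ is nonzero. On the support of $P$ we have $|\xi_t|\ge KD-1$. Thus $F-A$ vanishes on the resonant set.

We now compute one echo. On the supports involved,
$$|\xi l-k\zeta|=K\eta\,(1+O(K^{-1})),\qquad \int_{J_j}\frac{dt}{d_t(p)}=\frac{\pi}{j^2K^2}(1+O(K^{-1})).$$
The factor $\xi l-k\zeta$ has the sign of $l$, so each wave has a single sign. For $t\le2H$ all viscous factors are $1+O(K^{-1})$, since $\nu(N\eta)^2H=N^{-7}/K$. Hence, from the end of $J_j$ until time $2H$, each of $G_{j-1}^\alpha$ and $B_j^\alpha$ has mass
$$(1+O(K^{-1}))\frac{\pi\varepsilon H}{j^2}|G_j^\alpha|_1=(1+O(K^{-1}))\frac{N^2}{j^2}|G_j^\alpha|_1 .$$
By Duhamel's formula, the same expression bounds their norms $\int\sup_t|\cdot|\,dp$. On $[2H,T_1]$, the viscous factor of $G_0^\alpha$ is $1+O(N^{-84})$.

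The waves $G_j^\alpha,B_j^\alpha$ are linear in $b$. Choose $b$ so that $|G_0^0(T_1)|_1=1/(\pi\eta)$. Then
$$|G_0^\alpha(t)|_1=(1+O(N^{-1}))\frac{\gamma^\alpha}{\pi\eta}\qquad(2H\le t\le T_1), \tag{4.2}$$
$$\int\sup_t|g|\,dp\lesssim\frac{\gamma^\alpha}\eta\Big(\frac{j!}{N^j}\Big)^2\qquad\text{for }g=G_j^\alpha\text{ or }g=B_{j+1}^\alpha. \tag{4.3}$$
In particular, by Stirling's formula,
$$b\lesssim Ne^{-2N}/\eta. \tag{4.4}$$

### 4.2. The weight

Let
$$\Phi(x)=\int_0^x\log_+\frac{N+1}z\,dz .$$
This function is nondecreasing, concave and subadditive. It satisfies $e^{\Phi(x)}=(e(N+1)/x)^x$ for $x\le N+1$, and it equals $N+1$ for larger $x$. Put
$$m_t(k)=\begin{cases}1,&k=0,\\ \min(e^{Nt/T_1},\gamma^{-1}),&k\in K\mathbb Z\setminus\{0\},\\ \gamma^{-1},&k\notin K\mathbb Z,\end{cases}$$
$$w_t(p)=m_t(k)\exp\Big(\Phi\Big(\frac{|k|}K\Big)+\frac{|k|}{NK}+\Big(1+\Phi\Big(\frac Ht\Big)\Big)\frac{|\xi|}\eta\Big). \tag{4.5}$$

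We have $m_t(k+l)\le\max(m_t(k),m_t(l))$. Writing $z=N^2(t-s)/T_1$ and using (2.1) and (2.2), we also get
$$\frac{m_t(k)E(t,s,p)}{m_s(k)}\le\sup_{z\ge0}e^{z/N-z^3/12}\le e^{2N^{-3/2}}. \tag{4.6}$$
The exponent in (4.5) is subadditive in $p$ and nonincreasing in $t$. So $w$ is admissible.

**Lemma 5.** Condition (P) holds with $\kappa=1/N$.

*Proof.* Let $q=(l,\zeta)\in\operatorname{supp}P$ and $p'=p+q=(k',\xi')$. Suppose that $(s,p)$ and $(t,p')$ are resonant and $t\ge s$. Then $|k't-ks|\le3a\le3K^{-2}s$, so
$$k'(t-s)=-ls+O(K^{-2}s),\qquad l=\pm K.$$
Thus $k'$ is nonzero, both $k$ and $k'$ have sign opposite to $l$, and $|k|=|k'|+K$. In particular, only one of $P^\pm$ contributes for a given $p$, and $m_s(k')=m_s(k)$. Moreover,
$$\frac{\theta_t}{\theta_s}=\frac st=(1+O(K^{-2}))\frac{|k'|}{|k|},\qquad \frac{|\xi'|}\eta\Big(\frac Hs-\frac Ht\Big)\ge\frac{|k|-|k'|-3a/s}K\ge1-K^{-2}.$$
By the concavity of $\Phi$, and since $\Phi'(H/s)\le N$,
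$$\Phi\Big(\frac{|k|}K\Big)-\Phi\Big(\frac{|k'|}K\Big)\ge\log\frac{(N+1)K}{|k|},$$
$$\Big(\Phi\Big(\frac Hs\Big)-\Phi\Big(\frac Ht\Big)\Big)\frac{|\xi'|}\eta\ge\log\frac{(N+1)s}H-NK^{-2}.$$
Together with (4.6) and $|\xi'-\xi|\le1$, these inequalities give
$$w_t(p')E(t,s,p')\le(1+O(N^{-3/2}))\frac{|k|H}{(N+1)^2Ks}\,w_s(p).$$

We also have $|P^\pm|_1\le\varepsilon$ and $e^{[q]/M}\le e^{3/N^2}$. Lemma 3 gives $c_s(p,q)\le(Ks+1)v_s(p)$ and bounds $\int v_t(p')\,dt$. The left side of (P), divided by $\theta_sv_s(p)w_s(p)$, is therefore at most
$$(1+O(N^{-3/2}))\;\varepsilon\cdot Ks\cdot\frac{|k'|}{|k|}\cdot\frac\pi{|k'|}\cdot\frac{|k|H}{(N+1)^2Ks}=(1+O(N^{-3/2}))\frac{N^2}{(N+1)^2}\le1-\frac1N.\qquad∎$$

### 4.3. The error

Wherever $G_j^\alpha$ or $B_{j+1}^\alpha$ is nonzero, we have
$$|k|/K\le j+\tfrac52,\qquad \Phi(H/t)\le\Phi(j+\tfrac32),\qquad [p]\lesssim NKT_1.$$
For $j=N$, the second inequality holds because $\Phi$ is constant beyond $N+1$. By subadditivity, $w_t^+\lesssim\gamma^{-\alpha}N^4e^{2\Phi(j)}$ on these supports for $t\le2H$. Stirling's formula gives $e^{\Phi(j)}j!/N^j\lesssim N^{1/2}$.

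After time $2H$, every wave solves $Lg=0$, so admissibility controls its weighted size. By (4.3), each wave in $G$ therefore has $X^+$ norm $O(N^5/\eta)$. Summing, and using parts (c) and (d) of Lemma 3, we get
$$X^+(G)\lesssim\frac{N^6}\eta,\qquad X^+(P)\lesssim\frac{N^3}H,\qquad Y^+(A)\lesssim\frac{N^6}{K\eta},\qquad Y^+(F-A)\lesssim\frac{N^4}{K^2\eta},$$
$$Z^+(G)\lesssim KN^{-68},\qquad Z^+(F)\lesssim KN^{48}.$$
By (4.1) and (3.2),
$$e_X\lesssim\frac{N^{-62}}\eta,\qquad e_Y\lesssim\frac{N^{-63}}{K\eta}.$$

We may thus take $\Gamma=CKN^{48}$ and $\delta=C'N^{-14}/\eta$. The left side of (S1) is $O(N^{-21})$, with $\Gamma T_1Y^+(F)$ giving the largest bound. The left side of (S2) is $O(N^{-67})$. Proposition 4 yields
$$X(f-F)\lesssim\frac{N^{-14}}\eta,\qquad Y(f-F)\lesssim\frac1{K\eta}. \tag{4.7}$$

### 4.4. The state at time $T_1$

At time $T_1$ we have $m_{T_1}(k)=\gamma^{-1}$ for all $k\ne0$. By (2.1) and (2.2), all parts of $F$ with $|k|\ge K$ have been damped by a factor of at most $e^{-N^6/13}$ since time $2H$. Therefore
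$$f(T_1)=\big(G_0^0+G_0^1+\text{reflections}\big)(T_1)+S'_0+r_0.$$
Here $S_0'$ lives on $k=0$, $r_0$ lives on $k\ne0$, and
$$\int e^{|\xi|/\eta}|S_0'|\,dp\lesssim\frac{N^{-14}}\eta,\qquad\int e^{|\xi|/\eta+|k|/(NK)}|r_0|\,dp\lesssim\frac{N^{-14}\gamma}\eta. \tag{4.8}$$

We also need a bound on the mean velocity. If $p+q=(0,\xi')$, then $\xi l-k\zeta=-k\xi'$, so $c_t(p,q)\le|\xi'|v_t(p)$. Since $f(D,0,\cdot)=0$, Duhamel's formula gives
$$\int e^{|\xi|/\eta}\frac{|f(T_1,0,\xi)|}{|\xi|}\,d\xi\le Y(f)X(f)\lesssim\frac{N^9}{\eta^2}. \tag{4.9}$$

## 5. Second stage: the echo train

Now take $I=[T_1,T_2]$, $h=T=T_2$ and $w\equiv1$. The letters $F$, $P$ and $A$ are redefined in this section.

### 5.1. The approximate solution

Let $S^+$, $W_1$ and $S'$ solve $Lg=0$ with values $G_0^0(T_1)$, $G_0^1(T_1)$ and $S_0'$ at time $T_1$. Let $S^-$ be the reflection of $S^+$, and put $P=S^++S^-$.

For $1\le j\le n$, let $I_j=[(j-\frac14)\eta,(j+\frac14)\eta]$. Define, with zero data at $T_1$,
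$$LW_{j+1}=\mathbf 1_{I_j}Q(W_j,S^+),\qquad LW'_j=\mathbf 1_{I_j}Q(W_j,S^-).$$
These waves live on $k=1$. With
$$\rho=2N^5/D,$$
the wave $W_j$ is supported in $|\xi-j\eta|\le\rho$, and $W_j'$ is supported in $|\xi-(j-1)\eta|\le\rho$.

Let $W$ be the sum of all the $W_j$, all the $W_j'$, and their reflections. Let $A$ be the sum of the $\mathbf 1_{I_j}W_j$ with $j\le n$ and their reflections. Then $W-A$ vanishes on the resonant set. For $F=P+S'+W$ we have
$$f(T_1)-F(T_1)=r_0,\qquad \mathcal E=Q(F-A,F)+Q(A,S'+W). \tag{5.1}$$

In each echo, $|\xi l-k\zeta|=|\zeta|=\eta+O(1)$ and $\int_{I_j}dt/d_t=\pi+O(1/\eta)$. Again each wave has a single sign. Since $\nu\eta^2T_2\lesssim N^{-5}$,
$$\frac{1-O(N^{-5})}{\pi\eta}\le|S^\pm(t)|_1\le\frac1{\pi\eta}.$$
From its creation until the end of $I_j$, the wave $W_j$ has $|\xi_t|\le2\eta$. This period lasts at most $2\eta$, so the viscous factor is $1+O(N^{-9})$. Each echo therefore multiplies the mass by $1+O(N^{-5})$. Since $n=N^4$, we obtain, for $1\le j\le n$,
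$$|W_j(t)|_1=(1+O(N^{-1}))\frac\gamma{\pi\eta}\qquad\text{for }(j-\tfrac34)\eta\le t\le(j+\tfrac14)\eta. \tag{5.2}$$
For $j=1$ this holds from time $T_1$. The same computation shows that each $W_j$ and each $W_j'$ has $X^+$ norm $O(\gamma/\eta)$.

### 5.2. The error

**Lemma 6.** Condition (P) holds with $\kappa=1/(6n)$.

*Proof.* Let $q=(0,\zeta)\in\operatorname{supp}P$. Suppose that $(s,p)$ and $(t,p+q)$ are resonant and $t\ge s$. Then $|k(t-s)-\zeta|<2a$. So $k\ne0$, $\zeta$ has the sign of $k$, and $t-s\ge\eta/(2|k|)$. Only one of $S^\pm$ contributes.

By parts (a) and (c) of Lemma 3, the left side of (P), divided by $\theta_sv_s(p)$, is at most
$$\frac{1+K^{-1}}{|k|}\,\sup\frac{\theta_t}{\theta_s},$$
where the supremum is over such $t$. This suffices if $|k|\ge2$. If $|k|=1$, then
$$\frac{\theta_t}{\theta_s}=1-\frac{t-s}{T_2+t}\le1-\frac1{5n},$$
which also suffices. ∎

From §5.1, (4.8) and Lemma 3(c),
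$$X^+(W)+Y^+(A)\lesssim\frac{n\gamma}\eta,\qquad Z^+(W)\lesssim n^2\gamma,$$
$$\eta X^+(P)+Z^+(P)\lesssim1,\qquad \eta X^+(S')+Z^+(S')\lesssim N^{-14}.$$
The sum $P+S'$ is the heat evolution of $f(T_1,0,\cdot)$, and $v_t\le1/(T_2|\xi|)$ on $k=0$. So (4.9) and Lemma 3(d) give
$$Y^+(F-A)\lesssim\frac{N^9}{\eta^2}+\frac{\mu n\gamma}\eta\lesssim\frac{\gamma}{K^2\eta}.$$
On $k\ne0$ we have $V_{T_1}\lesssim1$. Thus (4.8), (5.1) and (3.2) yield
$$e_X\lesssim N^{-10}\gamma/\eta,\qquad e_Y\lesssim N^{-6}\gamma/\eta .$$

Take $\Gamma=C$ and $\delta=C'N^{-2}\gamma/\eta$. The left side of (S1) is $O(N^{-10})$, whereas $\kappa=N^{-4}/6$. The left side of (S2) is $O(N^{10}/K)$. Proposition 4 gives
$$\sup_{T_1\le t\le T_2}|f(t)-F(t)|_1\lesssim N^{-2}\gamma/\eta. \tag{5.3}$$

## 6. Proof of Theorem 1

**Size of the datum.** The Fourier transform of $\omega_{\rm in}$ is smooth and compactly supported in $k\ne0$. Hence $u_{\rm in}$ is Schwartz, has zero average in $x$, and satisfies $\|u_{\rm in}\|_{H^{\sigma+1}}\le\sqrt2\|\omega_{\rm in}\|_{H^\sigma}$.

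The physical frequencies at the initial time are $(k,\xi-kD)$. For $P^\pm$ they have size $O(K^6)$, and the $L^2$ norm is
$$O(\varepsilon D^{1/2})=O(N^{425}\nu^{1/3}).$$
This contributes $O(N^{425+721\sigma}\nu^{1/3})$ to the $H^\sigma$ norm.

For $G_N^\alpha$ the Sobolev weight is at most $(2\eta)^\sigma\le\nu^{-\sigma}\le e^N$. By (4.4), the contribution is
$$O(e^NbD^{1/2})=O(N^{304}e^{-N}\nu^{1/3}).$$
The stated bound on $u_{\rm in}$ follows.

For the three lower bounds, note that physical times in $[0,N\nu^{-1/3}]$ correspond to $t\in[D,n\eta+D]$. Note also that
$$\gamma\eta^{-1}\rho^{-1/2}\ge N^{60}\nu^{1/3}. \tag{6.1}$$

**Part 1.** By Cauchy–Schwarz, Plancherel and (6.1), it suffices to find, for each $t$, some $k\ne0$ and $\xi_*$ with
$$\int_{|\xi-\xi_*|\le\rho}|f(t,k,\xi)|\,d\xi\ge\frac\gamma{4\eta}. \tag{6.2}$$

- For $D\le t\le2H$, take $(k,\xi_*)=(K,0)$. There the first approximate solution equals $P^+$, whose mass is at least $\varepsilon/2$. The error is bounded by (4.7).
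- For $2H\le t\le T_1$, take $(1,\eta)$. Use (4.2) and (4.7), noting that $w_t\ge\gamma^{-1}$ on $k=1$.
- For $t\ge T_1$, take $(1,j\eta)$, where $t$ lies in the range of (5.2). The only other wave at these frequencies is $W'_{j+1}$, which has not yet been created. Use (5.2) and (5.3).

**Part 2.** Let $t=j\eta$ with $1\le j\le n$. The coefficient of $e^{ix}$ in $u^2$ is
$$-i\int\frac{f(t,1,\xi)}{1+(\xi-t)^2}\,e^{i(\xi-t)y}\,d\xi .$$
The wave $W_j$ has a single sign and is supported in $|\xi-t|\le\rho$. For $|y|\le1/\rho$, its contribution therefore has modulus at least $(1+\rho^2)^{-1}\cos(1)\,|W_j(t)|_1$.

All other waves have $|\xi-t|\ge\eta/2$ and contribute $O(n\gamma\eta^{-3})$. By (5.3), the error contributes $O(N^{-2}\gamma/\eta)$. So the coefficient has modulus at least $\gamma/(8\eta)$ for $|y|\le1/\rho$.

By (6.1), $\|u^2\|_{L^2}\ge\nu^{1/3}$ at each physical time $j\eta-D$. These times are spaced $\eta=N^{-3}\nu^{-1/3}$ apart and run from $\eta-D$ to $N\nu^{-1/3}-D$. This proves part 2.

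**Part 3.** For $T_1\le t\le T_2$, inequality (6.2) also holds with $(k,\xi_*)=(0,\eta)$. This follows from the mass of $S^+$, (4.8) and (5.3). Hence
$$\|\bar\omega\|_{H^\sigma}\ge(\eta/2)^\sigma\nu^{1/3}\ge(N^{-4}\nu^{-1/3})^\sigma\nu^{1/3}.\qquad∎$$
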